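\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{property}[theorem]{Property}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oM}{\overline{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Embedded minimal surfaces of finite total curvature]{On the conformal types of embedded minimal surfaces of finite total curvature in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely punctured compact Riemann surface admits a proper conformal minimal embedding of finite total curvature into $\R^4$. This answers a question stated by Alarc\'on and Vrhovnik. The dimension four cannot be lowered.
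\end{abstract}

\maketitle

\section{Introduction}

Let $\oM$ be a compact connected Riemann surface of genus $g$ and let $P_1,\dots,P_s$ be distinct points of $\oM$, with $s\geq1$. The surface $M=\oM\setminus\{P_1,\dots,P_s\}$ is said to be of {\it finite conformal type}, and the points $P_j$ are its {\it punctures}. A holomorphic function or $1$-form on $M$ is {\it algebraic} if it is meromorphic on $\oM$. We write $\cA$ for the ring of algebraic functions, and $\cH$ for the space of real harmonic functions $u$ on $M$ such that $\partial u$ is algebraic.

An immersion $X=(X_1,\dots,X_n)$ of an open Riemann surface into $\R^n$ is a {\it conformal minimal immersion} if its components are harmonic and $\sum_k(\partial X_k)^2=0$. We identify $\R^4$ with $\C\times\R^2$. For a map $X=(H,X_3,X_4)$ the last equation then becomes
\begin{equation}\label{conf}
\partial H\,\partial\overline H+(\partial X_3)^2+(\partial X_4)^2=0 .
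\end{equation}
The immersion is {\it complete} if the induced metric is complete, which is the case when $X$ is proper. Its {\it total curvature} is the integral of the Gauss curvature. By the theorem of Chern and Osserman \cite{CO}, a complete conformal minimal immersion has finite total curvature if and only if its domain is of finite conformal type and its components belong to $\cH$.

\begin{example}\label{ex:complex}
Complex curves are minimal. Since $M$ is an affine algebraic curve, it has a closed algebraic embedding into $\C^3$. This is a proper conformal minimal embedding of finite total curvature into $\R^6$. In general there is no such algebraic embedding into $\C^2$. Indeed, a smooth plane curve $\{f(x,y)=0\}$ carries the nowhere vanishing algebraic form $dx/f_y$, so some canonical divisor of its compactification is supported on the punctures.
\end{example}

Alarc\'on and Vrhovnik \cite{AV} state as an open question whether every surface of finite conformal type admits a complete conformal minimal embedding of finite total curvature into $\R^4$, or even into $\R^5$. We answer it as follows.

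\begin{theorem}\label{main}
Let $\oM$ be any compact connected Riemann surface and let $M$ be the complement of any nonempty finite subset of $\oM$. Then there is a proper conformal minimal embedding $X\colon M\to\R^4$ of finite total curvature.

Consequently, an open Riemann surface admits a complete conformal minimal embedding of finite total curvature into $\R^4$ if and only if it is of finite conformal type.
\end{theorem}

The proof is completed in Section \ref{sec:proof}. Complete {\it immersions} of finite total curvature with any finite conformal type exist already in $\R^3$, by Pirola \cite{Pirola} (see also \cite{AL1}). Proper conformal minimal embeddings into $\R^5$, with no control of the curvature, were constructed by Alarc\'on, Forstneri\v c and L\'opez \cite{AFL}. Non-holomorphic embedded examples of finite total curvature in $\R^4$, with special conformal types, are given in \cite{Lee, SV2}. The closest result to ours is that of Alarc\'on and L\'opez \cite{AL2}: every open Riemann surface has a proper {\it harmonic} embedding into $\R^4$. Their maps are not required to be conformal or to have components in $\cH$.

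From \cite{AL2} we take the idea of separating the fibers of a simply branched holomorphic function by two harmonic functions, chosen one after the other. Our functions are asymptotic to real parts of monomials, so they define trigonometric braids of the kind studied by Soret and Ville \cite{SV1, SV2}.

\section{Normal form of a branched covering}\label{sec:cover}

In this section we present $M$ as a covering of the plane whose ramified part splits into pieces with at most two sheets.

Every class in $H^1(M,\C)$ is represented by an algebraic $1$-form. Fix a vector space $\Omega$ of algebraic $1$-forms which is mapped isomorphically onto $H^1(M,\C)$. Fix an integer $N\geq 2g+5$, with $N\equiv1\pmod 4$, greater than the orders of the poles of all forms in $\Omega$. Put $d=sN$.

\begin{lemma}\label{L:F}
There is $F\in\cA$ with a pole of order $N$ at each puncture, whose critical points in $M$ are simple and have distinct images.
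\end{lemma}

\begin{proof}
Consider the space of $F\in\cA$ with poles of order at most $N$. Since $d-4\geq 2g-1$, the Riemann--Roch theorem shows that any effective divisor of degree at most $4$ imposes independent conditions on it. A pole of smaller order at $P_j$ is one condition. A multiple zero of $dF$ at a point $x\in M$ is two conditions. For $x\neq x'$, the equations $dF(x)=dF(x')=0$, $F(x)=F(x')$ are three conditions. Letting $x,x'$ vary, we see that a general $F$ avoids all these cases.
\end{proof}

By the Riemann--Hurwitz formula, $F\colon M\to\C$ has $m=2g-2+d+s$ critical points $x_1,\dots,x_m$. We fix $f_1,\dots,f_m\in\cA$ such that $df_k(x_l)\neq0$ if and only if $k=l$.

Let $o\in\C$ be a regular value of $F$. Join it to the critical values by $m$ arcs which meet only at $o$. The monodromy around these arcs is a list of $m$ transpositions of $F^{-1}(o)$. They generate the symmetric group, and their product consists of $s$ cycles of length $N$. We use the following form of the Clebsch--Hurwitz theorem, due to Kluitmann \cite{K}: {\it two lists of $m$ transpositions, each generating the symmetric group, which have the same product are related by Hurwitz moves.} Each Hurwitz move is induced by a change of the arcs.

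Put $t_k=(k\;\;k+1)$ for $1\leq k<d$. Consider the list formed by the $t_k$ with $k$ odd, followed by the $t_k$ with $k$ even, where $t_1$ is taken $2g+1$ times, $t_k$ is taken twice if $N$ divides $k$, and the others are taken once. This list has length $m$. Its product permutes cyclically each {\it block} $\{(j-1)N+1,\dots,jN\}$. Hence we can choose the arcs and the numbering of $F^{-1}(o)$ so that this list is the monodromy of $F$.

\begin{example}
For $g=0$, $s=2$ and $N=5$ the list is $t_1,t_3,t_5,t_5,t_7,t_9;\ t_2,t_4,t_6,t_8$.
\end{example}

Thickening the arcs with odd $k$, and those with even $k$, we obtain closed Jordan discs $S_1,S_2$ with piecewise smooth boundaries and $S_1\cap S_2=\{o\}$. Their interiors contain the critical values. Put $S=S_1\cup S_2$ and $K=F^{-1}(S)$. A {\it piece} is a connected component of $F^{-1}(S_1)$ or of $F^{-1}(S_2)$.

A conformal map $\Psi\colon\{|\zeta|>1\}\to\C\setminus S$ extends continuously to the unit circle. After a rotation, it maps an arc $|\arg\zeta|\leq\gamma$ onto $\partial S_1$ and the complementary arc onto $\partial S_2$, where $0<\gamma<\pi$. Enlarging $S_1$ slightly decreases the harmonic measure of $\partial S_2$, so we may assume that $\gamma\neq\pi/2$. Multiplying $F$ and $S$ by a constant, we may also assume that $\Psi(\zeta)=\zeta+O(1)$ at infinity.

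The set $M\setminus K$ consists of punctured neighborhoods $E_1,\dots,E_s$ of the punctures, which we number according to the blocks. On each of them there is a coordinate
\[
z\colon E_j\longrightarrow\{|z|>1\}\qquad\text{with}\qquad F=\Psi(z^N)=z^N+O(1).
\]
Its inverse extends continuously to the unit circle, and we denote by $\beta_j(\theta)\in\partial K$ the image of $e^{i\theta}$. The points over $o$ cut the curve $\beta_j$ into $2N$ arcs $I_{j,l}$, $l\in\Z/2N\Z$, where $I_{j,l}$ is centered at $\theta=\pi l/N$. This arc lies over $\partial S_1$ if $l$ is even and over $\partial S_2$ if $l$ is odd. For $\rho>1$ we denote by $K_\rho$ the union of $K$ and the sets $\{|z|\leq\rho\}\subset E_j$.

\begin{proposition}\label{P:pieces}
The coordinates $z$ can be chosen so that $\beta_j(\theta)=\beta_j(-\theta)$ whenever $\beta_j(\theta)$ lies over $o$, and so that every piece is of one of the following types:
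\begin{enumerate}
\item[(a)] a double covering with boundary $I_{j,l}\cup I_{j,-l}$, where $0<l<N$;
\item[(b)] a double covering with boundary $I_{j,l}\cup I_{j+1,l}$, where $l\in\{0,N\}$;
\item[(c)] a single sheet with boundary $I_{j,l}$, where $l\in\{0,N\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The monodromy around $\partial S_1$ (resp.\ $\partial S_2$) is the product of the $t_k$ with $N\nmid k$ and $k$ odd (resp.\ even). The curve $\beta_j$ lifts these two loops alternately. Hence it runs through the points of the $j$th block in increasing order, makes a loop at the last point, returns in decreasing order, and makes a loop at the first point. Since $N$ is odd, one of the two loops lies over $\partial S_1$ and the other over $\partial S_2$.

Multiply $z$ by an $N$th root of unity so that the loop over $\partial S_1$ is $I_{j,0}$. Then the other loop is $I_{j,N}$, and the arcs $I_{j,l}$ and $I_{j,-l}$ join the same two points in opposite directions. This gives the first assertion. The pieces correspond to the orbits of the monodromy groups over $S_1$ and $S_2$. An orbit $\{k,k+1\}$ gives type (a) if $N\nmid k$ and type (b) if $N\mid k$. A fixed point gives type (c).
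\end{proof}

The {\it level} of a piece is $j$ in cases (a) and (c), and $j+\frac12$ in case (b).

We now compare the points of a fiber. Consider the triples $\tau=(j,k,\eta)$ with $1\leq j,k\leq s$, $\eta^N=1$ and $(k,\eta)\neq(j,1)$. For a function $w$ on $M\setminus K$ put
\[
D_\tau w(z)=w|_{E_j}(z)-w|_{E_k}(\eta z).
\]
Any two distinct points of $M\setminus K$ with the same image under $F$ occur in one of these differences. We use the same notation for boundary values at $|z|=1$.

Let $0<c<1$ and $\omega=e^{i\pi/4}$. Put
\[
A_\tau=c^j-c^k\bar\eta\neq0,\qquad a_\tau(\theta)=\re(A_\tau e^{-i\theta}),\qquad b_\tau(\theta)=\re(\omega A_\tau e^{i(N-1)\theta}).
\]
If $n\equiv-1\pmod N$ and $w=c^jz^n$ on each $E_j$, then $D_\tau w=A_\tau z^n$. A {\it crossing} of $\tau$ is a zero of $a_\tau$. All these zeros are simple.

\begin{lemma}\label{L:cross}
For $c$ small enough, every crossing $\theta$ of $\tau=(j,k,\eta)$ satisfies:
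\begin{enumerate}
\item if $j=k$, then $\eta e^{i\theta}=e^{-i\theta}$ and $\theta=\pi l/N$ with $N\nmid l$;
\item if $j<k$, then $\beta_j(\theta)$ belongs to a piece of type {\rm(a)} and $b_\tau(\theta)>0$;
\item in all cases $b_\tau(\theta)\neq0$, and $\beta_j(\theta)$ does not lie over $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j=k$, the distinct numbers $e^{i\theta}$ and $\eta e^{i\theta}$ have the same real part, which gives (1). Then $A_\tau e^{-i\theta}=\pm i|A_\tau|$ and $e^{iN\theta}=\pm1$, and (3) follows.

If $j<k$, then $A_\tau=c^j(1+O(c))$ and $\theta=\pm\pi/2+O(c)$. So $\beta_j(\theta)\notin I_{j,0}\cup I_{j,N}$ and $e^{i(N-1)\theta}=1+O(c)$, which gives (2). Moreover $e^{iN\theta}=\pm i+O(c)$ is different from $e^{\pm i\gamma}$, which gives (3). The case $j>k$ follows by exchanging the two points of the fiber, which changes the signs of $a_\tau$ and $b_\tau$.
\end{proof}

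We fix such a number $c$.

\section{Technical tools}

We will use Royden's version of the Runge theorem \cite{Royden}: {\it if $L\subset M$ is compact and $M\setminus L$ has no relatively compact component, then every function holomorphic near $L$ is a uniform limit on $L$ of functions in $\cA$ having the same $1$-jets at finitely many given points of $L$.} It applies to $L=F^{-1}(Y)$ whenever $Y\subset\C$ is compact and $\C\setminus Y$ is connected.

A pair $(u,v)$ of real functions {\it separates} a set $L\subset M$ if $(F,u,v)$ is injective on $L$. It is {\it conformal at the critical points} if $\partial u\neq0$ and $\partial v=\pm i\,\partial u$ at each $x_l$, where the sign may depend on $l$. In that case $du\wedge dv\neq0$ at each $x_l$.

\begin{property}\label{stab}
Let $L\subset M$ be a compact set containing an open neighborhood $\mathcal O$ of $\{x_1,\dots,x_m\}$. Let $(u,v)$ be continuous on $L$, harmonic on $\mathcal O$ and conformal at the critical points, and assume that it separates $L$. Then there is $\delta>0$ with the following property: if $\mathcal O\subset L'\subset L$, any pair on $L'$ which is harmonic on $\mathcal O$ and uniformly $\delta$-close to $(u,v)$ separates $L'$. Moreover, any continuous extension of $(u,v)$ to $M$ separates a neighborhood of $L$.
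\end{property}

\begin{proof}
All harmonic pairs close to $(u,v)$ are injective on a fixed open disc $\Delta_l$ around $x_l$. Consider the pairs of distinct points of $L$ which have the same image under $F$ and do not both lie in one $\Delta_l$. They form a compact set, since $F$ is locally injective away from its critical points. Both assertions follow by compactness.
\end{proof}

We first separate the fibers over a disc, with precise information on the boundary. We write $\partial_r$ and $\partial_\theta$ for the derivatives in the polar coordinates of $z$.

\begin{lemma}\label{L:compact}
There are $\rho>1$ and $u,v\in\cH$ such that:
\begin{enumerate}
\item[(i)] $(u,v)$ separates $K_\rho$ and is conformal at the critical points;
\item[(ii)] $\operatorname{sign}D_\tau u(\rho e^{i\theta})=\operatorname{sign}a_\tau(\theta)$ for all $\tau$ and $\theta$;
\item[(iii)] if $\theta$ is a crossing of $\tau$, then $\partial_\theta D_\tau u\neq0$ and $\partial_rD_\tau u=0$ at $\rho e^{i\theta}$;
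\item[(iv)] if $\theta$ is a crossing of $\tau$, then $b_\tau(\theta)\,D_\tau v(\rho e^{i\theta})>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work first on $K$ and then pass to a slightly larger set.

\medskip
{\it Claim 1.} There is a continuous function $u_0$ on $K$, harmonic in the interior, with $du_0(x_l)\neq0$ for all $l$ and with all $u_0\circ\beta_j$ smooth, such that $D_\tau u_0(e^{i\theta})$ has the same sign as $a_\tau(\theta)$ and equals it near the crossings.

\medskip
By Proposition \ref{P:pieces}, the rule $\beta_j(\theta)\mapsto c^j\cos\theta$ defines a continuous function on $\partial K$. Its differences are the $a_\tau$. Solve the Dirichlet problem on each piece with these data. The differential of the solution at $x_l$ is obtained by integrating the data against a nonzero vector measure without atoms. Hence we can make all these differentials nonzero by a small change of the data, smooth in $\theta$ and supported away from the fibers over $o$ and over the crossings. This proves Claim 1.

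\medskip
{\it Claim 2.} There is $v_0\in\cH$ such that $(u_0,v_0)$ separates $K$, is conformal at the critical points, and satisfies $b_\tau(\theta)D_\tau v_0(e^{i\theta})>0$ at all crossings.

\medskip
Let $W$ be a two-sheeted piece over $S_k$, with involution $\iota$. Put $w=u_0-u_0\circ\iota$ on $W$ and $Y=F(\{w=0\})$. The function $w$ is not identically zero, because $dw=2du_0$ at the critical points in $W$. So the compact set $Y$ has empty interior. Its complement is connected. Indeed, a bounded component of $\C\setminus Y$ would lie in $S_k$, and $w$ would vanish over it by the maximum principle.

There is a holomorphic function $y$ near $W$ with $y\circ\iota=-y$ and $y^2=\prod_{x_l\in W}(F-F(x_l))$. It is a local coordinate at each $x_l\in W$. There we have $du_0=\re(\alpha_l\,dy)$ with $\alpha_l\neq0$, and $w=2\re(\alpha_ly)+O(|y|^3)$. Hence $y^2/|y|^2$ tends to $-\bar\alpha_l/\alpha_l$ as we approach $x_l$ along $\{w=0\}$. Thus $y^2/|y|^2$ defines a continuous function on $Y$ without zeros. It has a continuous square root, since $\C\setminus Y$ is connected. Multiplying the inverse of this root by a positive function, we get a continuous $h_0\colon Y\to\C^*$ such that
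\[
y\,h_0(F)\in\R\ \text{ on }\{w=0\},\qquad h_0(F(x_l))=\pm i\alpha_l .
\]
By Mergelyan's theorem there is a polynomial $h$ with $|h-h_0|<|h_0|$ on $Y$ and $h=h_0$ at the points $F(x_l)$, $x_l\in W$. Put $v_W=\re(y\,h(F))$. This function is odd under $\iota$, and on $\{w=0\}$ it vanishes only at the critical points. So $(u_0,v_W)$ separates $W$, and it is conformal at the critical points in $W$. On the pieces of type (c) put $v_W=0$.

By Lemma \ref{L:cross}(1), the two points of a crossing with $j=k$ lie in one piece of type (a), and each such piece contains exactly one such unordered pair. Replacing $v_W$ by $-v_W$ if necessary, we obtain the required sign there. Next, add constants to the functions $v_W$ so that distinct pieces have disjoint sets of values, and pieces of higher level have smaller values. At a crossing with $j<k$, the first point lies in a piece of level $j$ and the second in a piece of level at least $j+\frac12$. So the difference is positive, as required by Lemma \ref{L:cross}(2). The case $j>k$ is symmetric.

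By Lemma \ref{L:cross}(3), $u_0$ is injective on every fiber over a neighborhood of $o$ in $S$. Let $S'\subset S\setminus\{o\}$ be a union of two disjoint closed Jordan discs which contains the rest of $S$ and has the critical values in its interior. The $v_W$ together form the real part of a holomorphic function near $F^{-1}(S')$. Approximate this function by an element of $\cA$ with the same $1$-jets at the $x_l$, and let $v_0$ be its real part. Claim 2 follows from Property \ref{stab}.

\medskip
Extend $u_0$ continuously to $M$ by making it independent of $|z|$ on each $E_j$.

\medskip
{\it Claim 3.} For any $\delta>0$ and any $\rho>1$ close enough to $1$, there is $u\in\cH$ which satisfies (ii), (iii) and $|u-u_0|<\delta$ on $K_\rho$.

\medskip
Let $u_1$ solve the Dirichlet problem on $K_\rho$ with boundary values $u_0$. As $\rho\to1$, the distance from the points of $\overline{K_\rho\setminus K}$ to $\partial K_\rho$ tends to zero uniformly, while the diameters of the components of $\partial K_\rho$ are bounded below. By Beurling's estimate, the harmonic measure seen from such a point concentrates near that point. So $u_1-u_0\to0$ uniformly on $\overline{K_\rho\setminus K}$, and then on $K$ by the maximum principle. Fix $\rho$ with $|u_1-u_0|<\delta/2$ on $K_\rho$.

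Let $Q\subset\partial K_\rho$ be the finite set of points involved in the crossings. Let $\mathcal V$ be the space of functions harmonic near $K_\rho$, with the norm of $C^1(\partial K_\rho)$. It is dense in $C^1(\partial K_\rho)$, since it contains the solutions of the Dirichlet problem with real analytic data.

For $x\in Q$ consider the functional $w\mapsto\partial_rw(x)$ on $\mathcal V$. Up to a continuous functional, it is a nonzero multiple of the value at $x$ of the conjugate function of $\partial_\theta w$ on the circle containing $x$. Hence it is unbounded in the $C^1$ norm, and this unboundedness is local at $x$: the contribution of the data outside any neighborhood of $x$ is bounded. So no nontrivial linear combination of these functionals is continuous. By the Hahn--Banach theorem their common kernel is dense. Therefore the kernel contains a function $u_2$ which equals $u_1$ on $Q$ and is as close to $u_1$ in $C^1(\partial K_\rho)$ as we wish. The crossings are simple zeros, so $u_2$ satisfies (ii) and (iii).

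The set $K_\rho$ is a deformation retract of $M$. Thus $2\partial u_2=\chi+df$ with $\chi\in\Omega$ and $f$ holomorphic near $K_\rho$. The periods of $\chi$ are imaginary, so $\re\int\chi\in\cH$. Approximating $f$ on a neighborhood of $K_\rho$ by an element of $\cA$ with the same $1$-jets on $Q$, we obtain Claim 3.

\medskip
If $\delta$ is small, then $du$ is close to $du_0$ at the critical points. So there is a small $t\in\C^m$ such that $u$ and $v=v_0+\re\sum t_lf_l$ form a pair conformal at the critical points. Now (i) and (iv) follow from Claim 2 and Property \ref{stab}, provided that $\delta$ and $\rho-1$ are small enough.
\end{proof}

We have no control over these functions outside $K_\rho$. We will dominate them there by the following analogues of the Faber polynomials. Let $\cA_0$ be the set of $f\in\cA$ with $df(x_l)=0$ for all $l$. Fix $\rho'$ with $1<\rho'<\rho$.

\begin{lemma}\label{L:faber}
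There are constants $C>0$, $0<\lambda<1$ and functions $Z_n\in\cA_0$, $n\geq1$, such that $|Z_n|\leq C\lambda^n$ on $K_{\rho'}$ and
\[
|Z_n-c^j(z/\rho)^n|\leq C\lambda^n|z|^C\quad\text{on }E_j\cap\{|z|\geq\rho'\}.
\]
\end{lemma}

\begin{proof}
The set $\cA_0$ is a $\C[F]$-submodule of $\cA$ containing $\prod_l(F-F(x_l))\cA$. Hence it is free of rank $d$, and a basis $e_1,\dots,e_d$ restricts to a basis of the functions on any regular fiber. Let $G$ be the function equal to $c^j(z/\rho)^n$ on each $E_j$. By Cramer's rule $G=\sum G_k(F)e_k$, where the $G_k$ are holomorphic on $\C\setminus S$ and meromorphic at infinity. Let $[G_k]$ be the polynomial part of $G_k$ at infinity, and put $Z_n=\sum[G_k](F)e_k$.

Choose $1<\rho_1<\rho'<\rho_2<\rho$ and put $\lambda=\rho_2/\rho$. On the curves $\Gamma_\nu=F(\partial K_{\rho_\nu})$, $\nu=1,2$, we have $G_k=O(\lambda^n)$. Inside $\Gamma_2$, the polynomial $[G_k]$ is the Cauchy integral of $G_k$ over $\Gamma_2$. Outside $\Gamma_1$, the difference $[G_k]-G_k$ is the Cauchy integral of $G_k$ over $\Gamma_1$. Both estimates follow, since the $e_k$ grow polynomially.
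\end{proof}

\begin{proposition}\label{P:global}
There are arbitrarily large integers $p$ for which one can find an integer $q>p$ with $q\equiv1\pmod p$, functions $\hat u,\hat v\in\cH$ and nonzero numbers $C_j,C_j'\in\C$ such that:
\begin{enumerate}
\item[(i)] $(\hat u,\hat v)$ separates $M$ and is conformal at the critical points;
\item[(ii)] on $E_j$, as $z\to\infty$,
\[
\hat u=\re(C_jz^{Nq-1})+O(|z|^{Nq-2}),\qquad \hat v=\re(C'_jz^{Np-1})+O(|z|^{Np-2});
\]
\item[(iii)] the pair formed by the leading terms in {\rm(ii)} separates $M\setminus K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u,v$ be given by Lemma \ref{L:compact}. Enlarging $C$, we may assume that $|u|+|v|\leq C|z|^C$ on each $E_j$. Consider the point
\[
\Lambda=\bigl((i\bar A_\tau/A_\tau)^N\bigr)_\tau
\]
of a compact torus. Let $\mathcal G$ be the closed subgroup which it generates, and let $\nu$ be the number of components of $\mathcal G$. By Dirichlet's approximation theorem there is a sequence of integers $p\to\infty$, with $p\equiv1\pmod{2\nu}$, such that $e^{iN(p-1)\theta}\to1$ for every crossing $\theta$. Put $n=Np-1$. Then
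\begin{equation}\label{lim}
\re(\omega A_\tau e^{in\theta})\longrightarrow b_\tau(\theta)\neq0\quad\text{for every crossing $\theta$ of $\tau$.}
\end{equation}

Suppose that $|\re(\omega A_\tau e^{in\theta})|\leq\delta$ for some $\theta$ and some $\delta\geq0$. Then $(\omega A_\tau e^{in\theta})^2=-|A_\tau|^2+O(\delta)$. Since $\omega^2=i$, we get
\begin{equation}\label{double}
e^{2in\theta}=i\bar A_\tau/A_\tau+O(\delta),\qquad \re(-iA_\tau e^{i(2n+1)\theta})=a_\tau(\theta)+O(\delta).
\end{equation}
Put
\[
u_p=u+n^{-8}\re(-iZ_{2n+1}),\qquad v_p=v+\re(\omega Z_n).
\]
This pair is conformal at the critical points.

\medskip
{\it Claim.} For large $p$ in our sequence, $(u_p,v_p)$ separates $M$.

\medskip
It separates $K_{\rho'}$ by Lemma \ref{L:faber} and Property \ref{stab}. Suppose that, along a subsequence, $D_\tau u_p$ and $D_\tau v_p$ vanish at a point $z=\rho re^{i\theta}$ with $|z|\geq\rho'$. Here $\tau$ is fixed and $z$ depends on $p$. Put $T=r^n$. Both $n$ and $2n+1$ are congruent to $-1$ modulo $N$, so
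\begin{align}
D_\tau u(z)+n^{-8}rT^2\re(-iA_\tau e^{i(2n+1)\theta})&=O(\lambda^nr^C),\label{eu}\\
D_\tau v(z)+T\re(\omega A_\tau e^{in\theta})&=O(\lambda^nr^C).\label{ev}
\end{align}
If $\theta_*$ is a crossing of $\tau$, then near $\rho e^{i\theta_*}$ Lemma \ref{L:compact}(iii) gives
\begin{equation}\label{taylor}
D_\tau u(z)=c_*(\theta-\theta_*)+O\bigl((\theta-\theta_*)^2+(r-1)^2\bigr),\qquad c_*\neq0 .
\end{equation}
Passing to a further subsequence, we are in one of two cases.

Suppose first that $T\leq n^2$. We may assume that $z\to z_*$ with $\rho'\leq|z_*|\leq\rho$. By \eqref{eu}, $D_\tau u(z)=O(n^{-4})$. Hence $D_\tau u(z_*)=0$, and $D_\tau v(z_*)\neq0$ because $(u,v)$ separates $K_\rho$. By \eqref{ev}, $T$ is bounded away from zero. Thus $r=1+O(n^{-1}\log n)$ and $z_*=\rho e^{i\theta_*}$, where $\theta_*$ is a crossing. Now \eqref{taylor} gives $\theta-\theta_*=o(1/n)$. So $\re(\omega A_\tau e^{in\theta})\to b_\tau(\theta_*)$ by \eqref{lim}. By Lemma \ref{L:compact}(iv), the two terms on the left of \eqref{ev} have the same sign. The first is bounded away from zero, which is a contradiction.

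Suppose now that $T>n^2$. For large $n$ we have $r^C=T^{C/n}\leq T^{1/10}$, and \eqref{ev} gives $\re(\omega A_\tau e^{in\theta})=O(n^{-9/5})$. As a function of $\theta$ this expression has derivative $O(n)$. So by \eqref{lim} the distance from $\theta$ to the crossings of $\tau$ is at least $c_1/n$, and $|a_\tau(\theta)|\geq c_2/n$. Here and below the $c_k$ are positive constants. By \eqref{double}, the second term on the left of \eqref{eu} has the sign of $a_\tau(\theta)$, and its absolute value is at least $c_3n^{-9}T^2$.

If $T\geq n^5$, this is at least $c_3T^{1/5}$, whereas the other terms of \eqref{eu} are $O(T^{1/10})$. This is impossible. If $T<n^5$, then $r=1+O(n^{-1}\log n)$, so $(r-1)^2=o(1/n)$. By Lemma \ref{L:compact}(ii) and \eqref{taylor}, $D_\tau u(z)$ also has the sign of $a_\tau(\theta)$. Hence the left side of \eqref{eu} has absolute value at least $c_3n^{-5}$, whereas the right side is $O(\lambda^n)$. This contradiction proves the Claim.

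\medskip
Fix $p$ as in the Claim, so large that $n\geq C+1$ and that the left side of \eqref{lim} is nonzero at all crossings. It remains to arrange the congruence for $q$. Let $\mathcal T_\tau$ be the finite set of zeros of $\re(\omega A_\tau e^{in\theta})$ in $\R/2\pi\Z$. On this set $a_\tau\neq0$, and \eqref{double} holds with $\delta=0$.

Since $p$ is prime to $\nu$, the $p$th power map of $\mathcal G$ is onto. So the positive powers of $\Lambda^p$ are dense in $\mathcal G$. As $p$ is odd, there is an integer $\ell\geq1$ with $2\ell\equiv-1\pmod p$ and $\Lambda^\ell$ as close to the identity as we wish. Put $q=2p+2n\ell$. Then $q\equiv1\pmod p$ and $Nq-1=2n+1+2nN\ell$. By \eqref{double} we can choose $\ell$ so that
\begin{equation}\label{sgn}
a_\tau(\theta)\,\re(-iA_\tau e^{i(Nq-1)\theta})>0\quad\text{for all $\tau$ and all }\theta\in\mathcal T_\tau .
\end{equation}
Put $\hat v=v_p$ and $\hat u=u_p+\delta'\re(-iZ_{Nq-1})$, where $\delta'>0$. Then (ii) holds, and (iii) follows from \eqref{sgn}.

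If $D_\tau v_p(z)=0$ and $|z|$ is large, then $\theta=\arg z$ is close to $\mathcal T_\tau$. By \eqref{double} and \eqref{sgn}, both $D_\tau u_p(z)$ and $D_\tau\re(-iZ_{Nq-1})(z)$ then have the sign of $a_\tau(\theta)\neq0$. So $(\hat u,\hat v)$ separates $M\setminus K_R$ for some $R$ independent of $\delta'$. By the Claim and Property \ref{stab}, it separates $K_R$ when $\delta'$ is small. It is conformal at the critical points because $Z_{Nq-1}\in\cA_0$.
\end{proof}

The last tool is a model for the ends. It is an Enneper surface of higher order, with a fourth coordinate which removes its self-intersections.

\begin{lemma}\label{L:model}
Let $q>p\geq1$ with $q\equiv1\pmod p$, and let $b\in\C$ with $b^{2q}\notin\R$. For every $\mu\in[0,1]$ the map
\[
B_\mu\colon\C^*\to\C\times\R^2,\qquad B_\mu(\zeta)=\bigl((1-\mu)\zeta-\mu\bar\zeta^{\,2q-1},\ \re\zeta^q,\ \re(b\zeta^p)\bigr)
\]
is an injective immersion. Its last two components have no common zero.
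\end{lemma}

\begin{proof}
At a common zero of the last two components, $\zeta^{2q}$ and $b^2\zeta^{2p}$ would be real, and so would $b^{2q}$.

Let $H$ be the first component. For $\mu\in\{0,1\}$ it is a local diffeomorphism. For $0<\mu<1$ there is $k>0$ such that $(H,k\re\zeta^q,0)$ satisfies \eqref{conf}, and this map is an immersion because $\partial H\neq0$. So $B_\mu$ is an immersion.

For $\zeta=re^{i\theta}$ we have
\[
|H|^2=\bigl((1-\mu)r+\mu r^{2q-1}\bigr)^2-4\mu(1-\mu)(\re\zeta^q)^2 .
\]
Hence $B_\mu(\zeta)$ determines $r$. Suppose that $re^{i\theta}\neq re^{i\theta'}$ have the same image. Then $\cos q\theta=\cos q\theta'$, so $q(\theta'-\theta)$ or $q(\theta'+\theta)$ lies in $2\pi\Z$. In the first case $H(re^{i\theta'})=e^{i(\theta'-\theta)}H(re^{i\theta})$. This forces $H(re^{i\theta})=0$, and therefore $e^{2iq\theta}=1$. Thus in both cases we can write $\theta=\theta_0+\psi$ and $\theta'=\theta_0-\psi$, with $q\theta_0\in\pi\Z$ and $\sin\psi\neq0$.

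Comparing the first and the last components, we get
\[
(1-\mu)r\sin\psi+\mu r^{2q-1}\sin(2q-1)\psi=0,\qquad \im(be^{ip\theta_0})\sin p\psi=0 .
\]
Since $b^q\notin\R$, the second equation gives $p\psi\in\pi\Z$. As $p$ divides $q-1$, it follows that $\sin(2q-1)\psi=\sin\psi$. This contradicts the first equation.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

The second assertion of Theorem \ref{main} follows from the first and from the theorem of Chern and Osserman. To prove the first, take the data of Proposition \ref{P:global}, with $p$ so large that the poles of $f_1,\dots,f_m$ have order at most $Np-2$. Put
\[
\sigma=q-\frac1N,\qquad \kappa=\frac{2\sigma(2q-1)}{q(q+\sigma-1)} .
\]
Since $\sigma>q-1$, we have
\begin{equation}\label{kappa}
q\kappa>2q-1 .
\end{equation}
For $\tau=(j,k,\eta)$ and $|w|=1$ put
\[
\alpha_\tau(w)=(C_j-C_k\bar\eta)w^{Nq-1},\qquad \alpha'_\tau(w)=(C'_j-C'_k\bar\eta)w^{Np-1}.
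\]
By Proposition \ref{P:global}(iii), the real parts of these functions have no common zero. Hence we can choose a small $b\in\C$, with $b^{2q}\notin\R$, such that
\begin{equation}\label{bsmall}
|\re\alpha_\tau(w)|+|\re\alpha'_\tau(w)|>p\kappa|b|\,|\alpha_\tau(w)|\quad\text{for all $\tau$ and }|w|=1 .
\end{equation}
Put
\[
U=\hat u+\re F^q,\qquad V=\hat v+\re(bF^p).
\]
We have added functions of $F$, so $(U,V)$ separates $M$ and is conformal at the critical points. In particular $(F,U,V)$ is an injective immersion.

\medskip
We now solve equation \eqref{conf}. For small $\chi\in\Omega$ the form $dF+\chi$ has the same polar divisor as $dF$. So it has exactly $m$ zeros $x_l(\chi)$, which are simple and close to the $x_l$. For $t\in\C^m$ put $V^t=V+\re\sum t_lf_l$. Consider the equations
\[
\partial V^t=\pm i\,\partial U\quad\text{at }x_l(\chi),\qquad l=1,\dots,m,
\]
with the signs which hold for $t=0$ and $\chi=0$. They form an invertible linear system in $t$. Its solution $t(\chi)$ is smooth in $\chi$, and $t(0)=0$. The form
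\[
\varphi_\chi=-\frac{(\partial U)^2+(\partial V^{t(\chi)})^2}{dF+\chi}
\]
has no poles in $M$. So it is algebraic, and it depends smoothly on $\chi$.

By the implicit function theorem, for small $\eps>0$ there is $\chi=\chi_\eps\in\Omega$, with $\chi_\eps=O(\eps^2)$, such that $\chi+\eps^2\overline{\varphi_\chi}$ is exact. Integrating from a fixed base point, put
\[
H_\eps=F+\int\bigl(\chi+\eps^2\overline{\varphi_\chi}\bigr),\qquad V_\eps=V^{t(\chi)},\qquad X_\eps=(H_\eps,\ \eps U,\ \eps V_\eps).
\]
We have $\partial H_\eps=dF+\chi$ and $\partial\overline{H_\eps}=\eps^2\varphi_\chi$. Thus $X_\eps$ satisfies \eqref{conf}, and its real components belong to $\cH$. It remains to prove that $X_\eps$ is a proper injective immersion for small $\eps$.

\medskip
Write $\zeta=z^N$ on $E_j$. By the choice of $N$ we have $dF+\chi=(1+O(z^{-2}))\,d\zeta$. Proposition \ref{P:global}(ii) and the inequality $p<q$ give
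\[
\varphi_\chi=-\frac{q^2}{4}\,\zeta^{2q-2}\Bigl(1+\frac{2\sigma C_j}{qz}+O(z^{-2})\Bigr)d\zeta .
\]
Hence, with $\eps'=\eps^2q^2/(8q-4)$,
\begin{equation}\label{exp}
\begin{aligned}
H_\eps&=\zeta-\eps'\,\overline{\zeta^{2q-1}(1+\kappa C_j/z)}+O\bigl(|z|^{-2}(|\zeta|+\eps'|\zeta|^{2q-1})\bigr),\\
U&=\re\bigl(\zeta^q(1+C_j/z)\bigr)+O(|z|^{-2}|\zeta|^q),\\
V_\eps&=\re\bigl(\zeta^p(b+C_j'/z)\bigr)+O(|z|^{-2}|\zeta|^p).
\end{aligned}
\end{equation}
The remainders include the constants of integration and the terms in $\log|z|$. These estimates come from Laurent expansions, so they also hold for $|z|$ times the gradients of the remainders. They are uniform for $\eps$ in some interval $(0,\eps_0]$. By Lemma \ref{L:model}, there is $c_0>0$ such that, for large $|z|$ and all such $\eps$,
\begin{equation}\label{proper}
|\zeta|^{-q}|U|+|\zeta|^{-p}|V_\eps|\geq c_0 .
\end{equation}
In particular $X_\eps$ is proper.

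\medskip
{\it Claim.} There is $R$ such that $X_\eps$ is an injective immersion on $M\setminus K_R$ for all $\eps\in(0,\eps_0]$.

\medskip
Given a large number $L$, substitute $z=Lw$. Divide $H_\eps$, $U$ and $V_\eps$ by $L^N+\eps'L^{N(2q-1)}$, $L^{Nq}$ and $L^{Np}$, respectively. By \eqref{exp}, on $E_j$ we obtain the map
\begin{equation}\label{scaled}
w\longmapsto B_\mu(w^N)+L^{-1}J_{\mu,j}(w)+O(L^{-2}).
\end{equation}
Here $\mu\in[0,1]$ depends on $L$ and $\eps$ but not on $j$, the error is estimated in $C^1$ on compact subsets of $\C^*$, and
\[
J_{\mu,j}(w)=\Bigl(-\mu\kappa\,\overline{C_jw^{N(2q-1)-1}},\ \re(C_jw^{Nq-1}),\ \re(C'_jw^{Np-1})\Bigr).
\]
The maps $B_\mu$ form a compact family of immersions. So $X_\eps$ is an immersion for large $|z|$, uniformly in $\eps$.

Suppose that injectivity fails for every $R$. Then there are a sequence of parameters $\eps$ and a sequence of pairs of distinct points $x\in E_j$, $x'\in E_k$ with $X_\eps(x)=X_\eps(x')$, whose coordinates satisfy $|z|\geq|z'|\to\infty$. Put $L=|z|$, $w=z/L$ and $w'=z'/L$. We may assume that $j,k$ are fixed and that $\mu\to\mu_*$, $w\to w_*$, $w'\to w'_*$.

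The last two rescaled components at $x'$ are $O(|w'|^{Np})$. By \eqref{proper} it follows that $w'_*\neq0$. So $B_{\mu_*}$ takes the same value at $w_*^N$ and $(w'_*)^N$, and Lemma \ref{L:model} gives $w_*'=\eta w_*$ with $\eta^N=1$. The maps \eqref{scaled} converge in $C^1$ to an immersion, so they are eventually injective on a fixed neighborhood of $w_*$. Therefore $(k,\eta)\neq(j,1)$.

Put $\tau=(j,k,\eta)$ and $\zeta_*=w_*^N$. By \eqref{scaled},
\[
B_\mu(w^N)-B_\mu((w')^N)=-L^{-1}\bigl(J_{\mu,j}(w)-J_{\mu,k}(w')\bigr)+O(L^{-2}).
\]
Since $B_{\mu_*}$ is an immersion, $L(w^N-(w')^N)$ is bounded. We may assume that it converges to $\xi\zeta_*$ for some $\xi\in\C$. In the limit,
\[
(dB_{\mu_*})_{\zeta_*}(\xi\zeta_*)+J_{\mu_*,j}(w_*)-J_{\mu_*,k}(\eta w_*)=0 .
\]
Write $y=\xi\zeta_*^q$, $\alpha=\alpha_\tau(w_*)$ and $\alpha'=\alpha'_\tau(w_*)$. Multiply the first component by $\zeta_*^{q-1}$ and use $|\zeta_*|=1$. We obtain
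\begin{align}
(1-\mu_*)y-\mu_*(2q-1)\bar y-\mu_*\kappa\bar\alpha&=0,\label{t1}\\
q\re y+\re\alpha&=0,\label{t2}\\
\re(pb\,\xi\zeta_*^p)+\re\alpha'&=0.\label{t3}
\end{align}
The real part of \eqref{t1}, combined with \eqref{t2}, reads
\[
\bigl(1-\mu_*+\mu_*(q\kappa-2q+1)\bigr)\re y=0 .
\]
By \eqref{kappa} the coefficient is positive. Hence $\re y=0$ and $\re\alpha=0$. The imaginary part of \eqref{t1} is
\[
\bigl(1+\mu_*(2q-2)\bigr)\im y=-\mu_*\kappa\im\alpha,
\]
so $|\xi|=|y|\leq\kappa|\alpha|$. Then \eqref{t3} gives $|\re\alpha'|\leq p\kappa|b||\alpha|$. This contradicts \eqref{bsmall} and proves the Claim.

\medskip
By \eqref{proper} there is $R'>R$ such that, for all $\eps\in(0,\eps_0]$, the images of $K_R$ and of $M\setminus K_{R'}$ under $(U,V_\eps)$ are disjoint. As $\eps\to0$, the map $(H_\eps,U,V_\eps)$ converges to $(F,U,V)$ in $C^1$ on compact sets. So for small $\eps$ it is an injective immersion on $K_{R'}$, and the same is true of $X_\eps$. Together with the Claim, these two facts show that $X_\eps$ is an injective immersion on $M$.

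Being proper, $X_\eps$ is a complete embedding. Its components belong to $\cH$, so its total curvature is finite. This proves Theorem \ref{main}. \qed

\begin{example}
Let $M$ be the sphere with $s\geq3$ punctures. By the theorem of L\'opez and Ros \cite{LR}, the plane and the catenoid are the only complete embedded minimal surfaces in $\R^3$ of genus zero and finite total curvature. Hence $\R^4$ cannot be replaced by $\R^3$ in Theorem \ref{main}.
\end{example}

\begin{example}
Let $\oM$ have genus $g\geq2$ and let $M=\oM\setminus\{P\}$, where $P$ is not a Weierstrass point. Then $(2g-2)P$ is not a canonical divisor. By Example \ref{ex:complex}, $M$ is not isomorphic to a smooth algebraic curve in $\C^2$. So the one-ended surface given by Theorem \ref{main} is not a complex curve for any orthogonal complex structure on $\R^4$.
\end{example}

\begin{remark}
By \eqref{exp}, the form $\partial X_\eps$ has a pole of order $N(2q-1)+1$ at each puncture. The total curvature is $-2\pi$ times the degree of the generalized Gauss map \cite{CO}, so it equals
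\[
-2\pi\bigl(2g-2+s+sN(2q-1)\bigr).
\]
Our proof gives no bound for $q$ in terms of $g$ and $s$.
\end{remark}

\end{document}
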